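# Furstenberg's intersection theorem for nonlinear expanding maps and continued fractions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Shmerkin–Wu theorem bounds the dimension of the intersection of a $\times a$-invariant set and a $\times b$-invariant set. We prove the same bound for any two real-analytic expanding circle maps, unless some iterates of them are analytically conjugate on finite covers. In that case the bound fails. We also prove it for Gauss-invariant sets with bounded partial quotients against $\times a$-invariant sets and self-similar sets. The bounds hold for Assouad dimension and for all $C^1$ changes of coordinates.

## 1. Introduction

We write $\dim$ for Hausdorff dimension and $\dim_{\mathrm A}$ for Assouad dimension. The latter is the infimum of those $s$ such that, for $0<r<R$, every subset of diameter $R$ is covered by $O((R/r)^s)$ sets of diameter $r$. It dominates the upper box, packing and Hausdorff dimensions. We study the inequality
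$$\dim_{\mathrm A}\big(A\cap\varphi^{-1}B\big)\le\max\{0,\ \dim A+\dim B-1\}.\tag{1}$$

### Previous results

Furstenberg [Fu] conjectured (1), with Hausdorff dimension on the left, for invertible affine $\varphi$ and closed sets $A,B$ invariant under multiplication by multiplicatively independent integers. Shmerkin [Sh] and Wu [W1] proved this, even for upper box dimension. Austin [Au] gave a third proof.

Later work includes refinements for small sets by Yu [Yu], slices of carpets by Algom and Wu [AW], and several bases by Corso and Shmerkin [CS]. Most recently, Shmerkin and Usuki [SU] treated non-homogeneous self-similar sets under the open set condition and a Diophantine condition.

These results all concern piecewise linear dynamics. For nonlinear Cantor sets there are companion results on the dimension of sums (see [HS]), but they do not control individual intersections. To my knowledge, (1) was not known for the nonlinear pairs below, even for Hausdorff dimension and $\varphi=\mathrm{id}$.

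### New results

A map $S$ of $\mathbb R/\mathbb Z$ is *expanding* if $|S'|>1$. Call two such maps $S,T$ *commensurable* if a lift to $\mathbb R$ of some iterate $S^n$ is conjugate to a lift of some iterate $T^m$ by an analytic diffeomorphism $\Gamma$ of $\mathbb R$ satisfying $\Gamma(x+r_1)=\Gamma(x)+r_2$ for some nonzero integers $r_1,r_2$. This forces $(\deg S)^n=(\deg T)^m$.

**Theorem 1.** *For real-analytic expanding circle maps $S,T$, the following are equivalent.*

1. *Inequality (1) holds for all closed sets $A,B$ with $SA\subset A$ and $TB\subset B$, and all $C^1$ diffeomorphisms $\varphi$ between closed arcs.*
2. *$S$ and $T$ are not commensurable.*

*In particular, (1) holds whenever $|\deg S|$ and $|\deg T|$ are multiplicatively independent.*

The case $S=\times a$, $T=\times b$ contains the Shmerkin–Wu theorem.

Analyticity cannot be weakened to $C^\infty$. There is a $C^\infty$ expanding map of degree $5$ that equals $\times4$ on $[-\frac14,\frac14]$. The set of numbers with base-4 digits in $\{0,3\}$ has dimension $\frac12$ and is invariant under both maps.

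Let $E_M$ be the set of irrationals in $(0,1)$ whose partial quotients are at most $M$.

**Theorem 2.** *Let $B\subset E_M$ be closed and invariant under the Gauss map. Let $A$ be either a closed invariant set of any real-analytic expanding circle map, viewed in $[0,1]$, or any self-similar subset of $\mathbb R$ with the open set condition. Then (1) holds for every $C^1$ diffeomorphism $\varphi$ between compact intervals.*

No arithmetic hypothesis is needed. For example, $\dim E_2=0.5312\ldots$, so $E_2$ meets the middle-third Cantor set in dimension at most $0.163$. It meets the set of numbers with base-5 digits in $\{0,1\}$ in dimension zero.

**Corollary 3.** *Let $S,T$ be incommensurable real-analytic expanding circle maps. For all $x$ outside a set of packing dimension zero,*
$$\dim\overline{\{S^nx\}_{n\ge0}}+\dim\overline{\{T^nx\}_{n\ge0}}\ge1 .$$
*The same holds among badly approximable $x\in(0,1)$ when $T$ is the Gauss map and $S$ is any real-analytic expanding circle map.*

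### Method and credits

We turn a large intersection into a stationary process, following Furstenberg [Fu]. As in Austin's proof [Au], conditioning on a slope parameter costs no entropy. The earlier dynamical proofs then use that slopes are equidistributed by an irrational rotation, and no such rotation is available here.

Instead we show that if (1) fails, then the slope has zero entropy given the point (Section 5). This step compares two nearby directions using Hochman's inverse theorem [Ho]. That idea comes from Wu's projection theorem [W2]; see also Orponen [Or]. We then show that nonlinearity rules out zero entropy (Section 6). Theorem 1 needs an additional rigidity argument (Section 7).

## 2. A theorem for analytic systems

An *analytic system* $F=(f_i)$ is a finite family of self-maps of a compact interval $I_F$ with the following properties:

- each $f_i$ is analytic near $I_F$, and $0<|f_i'|<1$ on $I_F$;
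- for some nonempty open $O\subset I_F$, the sets $f_i(O)$ are disjoint subsets of $O$.

After a translation we assume $0\in I_F$. For a word $u=i_1\cdots i_n$, put $f_u=f_{i_1}\circ\cdots\circ f_{i_n}$. An *invariant set* is the image of a one-sided subshift under the coding map $(i_n)\mapsto\lim f_{i_1\cdots i_n}(0)$.

We use bounded distortion freely. Together with the open set condition, it gives the standard fact:
$$\text{a set of diameter }O(r)\text{ meets }f_u(I_F)\text{ for only }O(1)\text{ words }u\text{ with }|f_u'|\asymp r.\tag{2}$$

A *past* is a left-infinite word $\omega=\cdots\omega_{-2}\omega_{-1}$. Its *chart* (Sullivan's limit geometry, see [BF]) is
$$\psi_\omega=\lim_{n\to\infty}\frac{f_{u}-f_{u}(0)}{f_{u}'(0)},\qquad u=\omega_{-n}\cdots\omega_{-1}.$$
The $f_i$ contract a thin complex neighbourhood of $I_F$. On it, the chain rule expresses $\log\psi_\omega'$ as a geometrically convergent series. Hence $\psi_\omega$ is analytic, $\psi'_\omega\asymp1$ on $I_F$, and $\psi_\omega$ and all its derivatives depend continuously on $\omega$.

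Write $f\simeq g$ if $f=L\circ g$ for an invertible affine map $L$. Then
$$\psi_\omega\circ f_u\simeq\psi_{\omega u}.\tag{3}$$

A *transition* is a map $\psi_{\omega^*}\circ\psi_\omega^{-1}$ with $\omega\ne\omega^*$. It is analytic near its domain $\psi_\omega(I_F)$. We call $F$ *strongly nonlinear* if no transition is affine.

Systems $F$ and $G$ *share a transition* if there are transitions $\kappa_1$ of $F$ and $\kappa_2$ of $G$, and an invertible affine $L$, such that $\kappa_2\circ L\simeq\kappa_1$ as germs at some point $s$. Here $s$ and $L(s)$ must lie in the domains of $\kappa_1$ and $\kappa_2$ respectively.

**Theorem 4.** *Let $F=(f_i)$ and $G=(g_j)$ be analytic systems satisfying one of the following.*

*(a) Both are affine, and for some $d>0$ and infinitely many $N$ we have $\big|\log|f_u'|-\log|g_v'|\big|\ge N^{-d}$ for all nonempty words $u,v$ of length at most $N$.*

*(b) $F$ is affine and $G$ is strongly nonlinear.*

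*(c) Both are strongly nonlinear, and they share no transition.*

*Let $A,B$ be invariant sets of $F,G$, and let $\varphi:I_F\to\mathbb R$ be $C^1$ with nowhere vanishing derivative. Then*
$$\dim_{\mathrm A}(A\cap\varphi^{-1}B)\le\max\{0,\dim(A\times B)-1\}.$$

Case (a) is essentially the slicing theorem of [SU]. We include it because it takes only a few more lines. Cases (b) and (c) are new.

## 3. Entropy tools

Logarithms are in base 2, and $[X]_n$ is the dyadic interval of length $2^{-n}$ containing $X$. We write $H$ for entropy and $I(\cdot\,;\cdot)$ for mutual information. The notation $\mathbb P(X\mid\mathcal A)$ means the conditional probability of the value actually taken by $X$.

**Variational formula.** If $X$ is finite-valued and $V$ takes values in a compact metric space, then
$$H(X\mid V)=\inf_q\mathbb E[-\log q(X\mid V)],\tag{4}$$
where $q$ ranges over strictly positive probability vectors depending continuously on $V$. In particular, $H(X\mid V)$ is upper semicontinuous in the law of $(X,V)$.

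**Couplings.** Let $\Theta$ be finite-valued and let $\mathcal A$ be a $\sigma$-algebra. Let $V$ be an $\mathcal A$-measurable function of $\Theta$. Take a second copy of the probability space, marked by stars, with $\Theta^*=\Theta$ and conditionally independent of the first copy given $\Theta$. For any finite-valued $X$ and any $\sigma$-algebra $\mathcal E\supset\mathcal A$ of the first copy,
$$0\le H(X\mid\mathcal E)-H(X\mid\mathcal E\vee\mathcal A^*)\le I(\Theta;\mathcal A\mid V).\tag{5}$$
Indeed, the difference is at most $I(X,\mathcal E,\Theta;\mathcal A^*\mid V)=I(\Theta;\mathcal A^*\mid V)$.

**Rates.** Let $X_n$ take $2^{O(n)}$ values. We say that $X_n$ has *rate at most $s$ given $\mathcal A$* if it lies, with probability tending to 1, in an $\mathcal A$-measurable set of at most $2^{sn+o(n)}$ values. In that case, uniformly over $\mathcal H\supset\mathcal A$ and $E\in\mathcal H$ in any extension of the space,
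$$H(1_EX_n\mid\mathcal H)\le\mathbb P(E)\,sn+o(n).\tag{6}$$
Here $1_EX_n$ equals $X_n$ on $E$ and a dummy symbol elsewhere. To prove (6), first reveal whether $X_n$ lies in the given set.

For a measure $\mu$ on $\mathbb R$, let $H_L(\mu)$ be its entropy on dyadic intervals of length $2^{-L}$. A *level-$i$ component* of $\mu$ is its conditional measure on a dyadic interval of length $2^{-i}$, rescaled to $[0,1)$. A random component is obtained by choosing the interval according to $\mu$.

**Hochman's inverse theorem** [Ho, Theorem 2.7]. *For every $\varepsilon>0$ and $K\in\mathbb N$ there is $\delta>0$ such that the following holds for all large $L$. Let $\mu,\nu$ be probability measures on $[0,1]$ with $H_L(\mu*\nu)<H_L(\mu)+\delta L$. Then all but at most $\varepsilon L$ levels $i\in\{1,\dots,L\}$ are of one of two types:*

*(I) with probability $>1-\varepsilon$, the level-$i$ component of $\mu$ has $H_K>(1-\varepsilon)K$;*

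*(II) with probability $>1-\varepsilon$, the level-$i$ component of $\nu$ has $H_K<\varepsilon K$.*

We need a version for summands that are only nearly independent.

**Lemma 5.** *Fix $0<D'<1$ and an integer $K\ge4/(1-D')$. For a sequence of $n\to\infty$, let $U,W$ be uniformly bounded real random variables and $\mathcal B$ a $\sigma$-algebra, all depending on $n$. Assume that*
$$I([U]_n;[W]_n\mid\mathcal B)=o(n),\qquad H([U+W]_n\mid\mathcal B)\le H([U]_n\mid\mathcal B)+o(n).$$
*In each dyadic interval select, $\mathcal B$-measurably, at most $2^{D'K}$ dyadic subintervals of relative length $2^{-K}$. Let $B_i$ be the event that $[U]_{i+K}$ is not selected in $[U]_i$. Then*
$$H([W]_n\mid\mathcal B)\le3\sum_{i=1}^n\mathbb P(B_i)+o(n).$$

*Proof.* Fix $0<\varepsilon\le(1-D')/4$, and take $\delta$ and a large $L$ from Hochman's theorem.

First consider measures $\mu,\nu$ on $[0,1]$ and a fixed selection. Let $\mu(B_i)$ be the unselected mass at level $i$. A component giving mass at least $\frac12$ to its selected intervals has
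$$H_K\le1+(1+D')K/2\le(1-\varepsilon)K.$$
So $\mu(B_i)\ge\frac13$ at each level of type (I). Also
$$H_L(\nu)\le K+\sum_{i=1}^L\frac{H_{i+K}(\nu)-H_i(\nu)}K .$$
Each summand is at most 1, and is at most $2\varepsilon$ at levels of type (II). Hence
$$H_L(\nu)\le3\sum_{i=1}^L\mu(B_i)+3\varepsilon L+K+\delta^{-1}\big(H_L(\mu*\nu)-H_L(\mu)+C\big),\tag{7}$$
where the absolute constant $C$ makes the last bracket nonnegative. If the hypothesis of Hochman's theorem fails, the last term is at least $L$. So (7) holds for all $\mu,\nu$.

We may assume that $L$ divides $n$. For $0\le j<n/L$, put $\mathcal C_j=\mathcal B\vee\sigma([U]_{jL},[W]_{jL})$. Let $\mu_j,\nu_j$ be the conditional laws, given $\mathcal C_j$, of the fractional parts of $2^{jL}U$ and $2^{jL}W$. The chain rule and the first hypothesis give
$$\sum_jH([U]_{(j+1)L},[W]_{(j+1)L}\mid\mathcal C_j)=H([U]_n\mid\mathcal B)+H([W]_n\mid\mathcal B)-o(n).$$
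The chain rule also gives $\sum_j\mathbb EH_L(\mu_j)\le H([U]_n\mid\mathcal B)$, and likewise for $W$. It follows that
$$\sum_j\mathbb EH_L(\mu_j)=H([U]_n\mid\mathcal B)-o(n),\qquad\sum_j\mathbb EH_L(\nu_j)=H([W]_n\mid\mathcal B)-o(n),$$
and that $\sum_jI([U]_{(j+1)L};[W]_{(j+1)L}\mid\mathcal C_j)=o(n)$.

By Pinsker's inequality, the conditional joint law of $([U]_{(j+1)L},[W]_{(j+1)L})$ is on average $o(1)$-close in total variation to the product of its marginals. These laws live on $4^L$ points, and $L$ is fixed. So the entropy of the sum of the two left endpoints differs between the two laws by $o(1)$ on average. Therefore
$$\begin{aligned}\sum_j\mathbb EH_L(\mu_j*\nu_j)&\le\sum_jH([U+W]_{(j+1)L}\mid\mathcal C_j)+O(n/L)+o(n)\\&\le H([U+W]_n\mid\mathcal B)+O(n/L)+o(n).\end{aligned}$$
The last step uses that $\mathcal C_j$ leaves $O(1)$ possibilities for $[U+W]_{jL}$.

Apply (7) to $\mu_j,\nu_j$, take expectations and sum over $j$. By the second hypothesis,
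$$H([W]_n\mid\mathcal B)\le3\sum_{i=1}^n\mathbb P(B_i)+3\varepsilon n+O\big((K+\delta^{-1})n/L\big)+o(n).$$
Divide by $n$ and let $n\to\infty$, then $L\to\infty$, then $\varepsilon\to0$. ∎

## 4. A stationary model of a large intersection

In Sections 4–6 we suppose that the conclusion of Theorem 4 fails, and fix $\gamma_0$ with
$$\max\{0,\dim(A\times B)-1\}<\gamma_0<\dim_{\mathrm A}(A\cap\varphi^{-1}B).\tag{8}$$
Implied constants may depend on $F,G,\varphi$. Put $Q=I_F\times I_G$. For a pair of words $\xi=(\mathbf a,\mathbf b)$, possibly empty, put $\Phi_\xi=f_{\mathbf a}\times g_{\mathbf b}$.

**Proposition 6.** *There is an ergodic stationary process $(\xi_n,p_n,z_n)_{n\in\mathbb Z}$, where $\xi_n=(\mathbf a_n,\mathbf b_n)$ takes finitely many values, $p_n\in C(Q)$ and $z_n\in A\times B$, with the following properties.*

*(P1) For $m\le n$, both diagonal entries of the derivative of $\Phi_{m,n}:=\Phi_{\xi_m}\circ\cdots\circ\Phi_{\xi_{n-1}}$ have modulus $\asymp2^{m-n}$ on $Q$.*

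*(P2) $z_n=\Phi_{\xi_n}(z_{n+1})$ and $p_{n+1}=2\big(p_n\circ\Phi_{\xi_n}-p_n(\Phi_{\xi_n}0)\big)$.*

*(P3) $p_n(x,y)=\alpha_n\psi_\eta(x)-\beta_n\psi_\omega(y)$, where $|\alpha_n|,|\beta_n|\asymp1$, and where $\eta=\cdots\mathbf a_{n-2}\mathbf a_{n-1}$ and $\omega=\cdots\mathbf b_{n-2}\mathbf b_{n-1}$ are pasts for $F$ and $G$.*

*(P4) The block $\xi_{[0,n)}$ is determined by $p_0$ and the two concatenated words $\mathbf a_0\cdots\mathbf a_{n-1}$ and $\mathbf b_0\cdots\mathbf b_{n-1}$.*

*(P5) With $Y_n=p_n(z_n)$, we have $H\big(\xi_0\mid(\xi_i)_{i<0},(p_i,Y_i)_{i\le0}\big)\ge\gamma_0$.*

*Proof.* For arbitrarily large $N$ there are $m\ge0$ and a $2^{-m-N}$-separated subset of $A\cap\varphi^{-1}B$ with diameter at most $2^{-m}$ and at least $2^{\gamma_0N}$ points. Choose $x$ uniformly from this subset and put $y=\varphi(x)$. Fix codes of $x$ and $y$ in the two subshifts. Independently choose $\rho$ uniformly in $[1,2]$.

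For $n\ge0$, let $u_n,v_n$ be the shortest prefixes of the codes such that
$$\rho\,|\varphi(f_{u_n}I_F)|\le2^{-n},\qquad\rho\,|g_{v_n}I_G|\le2^{-n}.$$
Then $|f_{u_n}'|\asymp|g_{v_n}'|\asymp2^{-n}$. Define $\xi_n$ by $u_{n+1}=u_n\mathbf a_n$ and $v_{n+1}=v_n\mathbf b_n$; these words have bounded length. Let $z_n\in A\times B$ be the point coded by the tails following $u_n$ and $v_n$. Put
$$p_n(x',y')=2^n\rho\big(\varphi(f_{u_n}x')-\varphi(f_{u_n}0)\big)-2^n\rho\big(g_{v_n}y'-g_{v_n}0\big).$$
These functions vanish at 0 and are uniformly Lipschitz, so they lie in a fixed compact subset of $C(Q)$. Properties (P1) and (P2) hold for nonnegative indices.

Since $\varphi(x)=y$, we have $Y_n=2^n\rho(g_{v_n}0-\varphi(f_{u_n}0))$. Thus $(\rho,u_n,v_n)$ determines $\xi_i$ for $i<n$ and $(p_i,Y_i)$ for $i\le n$. By (2), $H(u_m,v_m)=O(1)$. On the other hand, $u_{m+N}$ leaves $O(1)$ possibilities for $x$. So
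$$\sum_{n=m}^{m+N-1}H(\xi_n\mid\rho,u_n,v_n)\ge\gamma_0N-O(1).$$
Extend the sequence by a constant to negative indices, shift it by an independent uniform time in $[m,m+N)$, and take a subsequential weak limit as $N\to\infty$. The limit is stationary and satisfies (P1) and (P2). It satisfies (P5) by upper semicontinuity.

For (P3), consider $n\ge L$ before taking the limit. The word $u_n$ ends with $\mathbf a_{n-L}\cdots\mathbf a_{n-1}$, whose length tends to infinity with $L$. So the normalization of $f_{u_n}$ is within $o_{L\to\infty}(1)$ of the chart of any past with this ending. The same holds for $v_n$. Moreover, $\varphi$ differs from an affine map by $o(2^{-n})$ on $f_{u_n}I_F$. These estimates are uniform and pass to the weak limit. Letting $L\to\infty$ gives (P3).

For (P4), let $\ell_n(\mathbf a)$ be the length of $p_n(f_{\mathbf a}I_F\times\{0\})$. Before taking the limit,
$$\ell_n(\mathbf a_n)\le\tfrac12<\ell_n(\mathbf a)\quad\text{for every proper prefix }\mathbf a\text{ of }\mathbf a_n.\tag{9}$$
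Fix $x$, $n$ and a word $\mathbf a$. As $\rho$ varies, $u_n$ takes $O(1)$ values, and for each of them $\ell_n(\mathbf a)$ is a constant times $\rho$. Hence $\mathbb P(|\ell_n(\mathbf a)-\frac12|<\varepsilon)=O(\varepsilon)$. So ties have probability zero in the limit, and (9) persists. Thus $\mathbf a_0$ is the shortest prefix $\mathbf a$ of $\mathbf a_0\cdots\mathbf a_{n-1}$ with $\ell_0(\mathbf a)\le\frac12$. The same argument recovers $\mathbf b_0$. Now (P2) gives $p_1$, and we continue inductively.

Finally, each $z_n$ is a function of the sequence $\xi$. By the ergodic theorem in backward time, invariant events are measurable with respect to $(\xi_i,p_i)_{i<0}$, modulo null sets. Hence the conditional entropy in (P5) is the average of its values on the ergodic components. Some component therefore satisfies (P1)–(P5). ∎

Put $\tau_n=(\alpha_n,\beta_n)$ and $\mathcal F_n=\sigma(\xi_{<n},\tau_n)$. By (3) and (P2), $\tau_{n+1}$ is obtained from $\tau_n$ by multiplying each coordinate by a nonzero function of $\xi_{\le n}$. Consequently, for $n\ge0$,
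$$\mathcal F_n=\mathcal F_0\vee\sigma(\xi_{[0,n)}),\qquad Y_n=2^n\big(Y_0-p_0(\Phi_{0,n}0)\big).\tag{10}$$
The $Y_n$ are uniformly bounded. From (2), (P1) and (P4) we get:
$$\mathcal F_0\text{ and a ball of radius }O(2^{-n})\text{ containing }z_0\text{ leave }O(1)\text{ possibilities for }\xi_{[0,n)}.\tag{11}$$
Define
$$h=H(\xi_0\mid\xi_{<0}),\qquad\gamma=H(\xi_0\mid\mathcal F_0,Y_0)\ge\gamma_0>0,\qquad D=h-\gamma\ge0 .$$

**Lemma 7.**

*(i) $H(\xi_{[0,n)}\mid\mathcal F_0)=hn$ and $H(\xi_{[0,n)}\mid\mathcal F_0,Y_0)=\gamma n$. Also $I(\xi_{[0,n)};\mathcal F_0)=o(n)$.*

*(ii) $\xi_{[0,n)}$ has rate at most $h$ given $\mathcal F_0$, and rate at most $\gamma$ given $(\mathcal F_0,Y_0)$.*

*(iii) $D<1$.*

*Proof.* Let $N_1,N_2$ be standard Gaussians, independent of each other and of the process. Put $\tau_n^\varepsilon=(\alpha_ne^{\varepsilon N_1},\beta_ne^{\varepsilon N_2})$. For $i\ge0$, the variables $\tau_0^\varepsilon$ and $\tau_i^\varepsilon$ determine each other given $\xi_{<i}$. By stationarity and the chain rule,
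$$n\,I(\xi_0;\tau_0^\varepsilon\mid\xi_{<0})=I(\xi_{[0,n)};\tau_0^\varepsilon\mid\xi_{<0})\le I(\tau_0;\tau_0^\varepsilon)<\infty .$$
The last quantity is finite because $\log|\alpha_0|$ and $\log|\beta_0|$ are bounded. Since $n$ is arbitrary, $\xi_0$ and $\tau_0^\varepsilon$ are conditionally independent given $\xi_{<0}$. Letting $\varepsilon\to0$ gives the same for $\tau_0$. So $H(\xi_0\mid\mathcal F_0)=h$, and (i) follows from (10) and $H(\xi_{[0,n)})=hn+o(n)$.

By (10) and Birkhoff's theorem, almost surely
$$\mathbb P(\xi_{[0,n)}\mid\mathcal F_0)=2^{-hn+o(n)},\qquad\mathbb P(\xi_{[0,n)}\mid\mathcal F_0,Y_0)=2^{-\gamma n+o(n)}.\tag{12}$$
This gives (ii).

Fix $\varepsilon>0$. For large $C$, the event that $\mathbb P(\xi_{[0,n)}\mid\mathcal F_0)\le C2^{-(h-\varepsilon)n}$ for all $n$ has positive probability. Restrict the conditional probability given $\mathcal F_0$ to this event and push it forward by $z_0$. By (11), the resulting measures on $A\times B$ give mass $O(r^{h-\varepsilon})$ to balls of radius $r$, and some of them are nonzero. Hence $h\le\dim(A\times B)$, and (8) gives (iii). ∎

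The next lemma describes the law of $Y_0$. Its first two parts are a Ledrappier–Young type formula; compare [FH].

**Lemma 8.**

*(i) $[Y_0]_n$ has rate at most $D$ given $\mathcal F_0$.*

*(ii) $H([Y_0]_n\mid\mathcal F_0)=Dn+o(n)$.*

*(iii) Put $\iota_{i,K}=-\log\mathbb P([Y_0]_{i+K}\mid\mathcal F_0,[Y_0]_i)$. For every $D'>D$,*
$$\lim_{K\to\infty}\limsup_{n\to\infty}\frac1n\sum_{i=1}^n\mathbb P(\iota_{i,K}>D'K)=0 .$$

*Proof.* (i) Condition on $\mathcal F_0$. Call a dyadic interval of length $2^{-n}$ *light* if it contains $Y_0$ with probability less than $2^{-(D+3\varepsilon)n}$. At most $2^{(h+\varepsilon)n}$ values of $\xi_{[0,n)}$ have probability at least $2^{-(h+\varepsilon)n}$. By (10), each is compatible with $O(1)$ values of $[Y_0]_n$.

Consider the event that one of these values occurs, that $[Y_0]_n$ is light, and that $\mathbb P(\xi_{[0,n)}\mid\mathcal F_0,Y_0)\le2^{-(\gamma-\varepsilon)n}$. Its probability is
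$$O\big(2^{(h+\varepsilon)n}\,2^{-(D+3\varepsilon)n}\,2^{-(\gamma-\varepsilon)n}\big)=O(2^{-\varepsilon n}).$$
By (12), the probability that $[Y_0]_n$ is light therefore tends to zero. At most $2^{(D+3\varepsilon)n}$ intervals are not light. Now let $\varepsilon\to0$ slowly.

(ii) The upper bound follows from (i). For the lower bound,
$$H([Y_0]_n\mid\mathcal F_0)\ge I(\xi_{[0,n)};[Y_0]_n\mid\mathcal F_0)=hn-\sum_{i=0}^{n-1}H(\xi_i\mid\mathcal F_i,[Y_0]_n).$$
By (10), $\mathcal F_i$ and $[Y_0]_n$ determine $Y_i$ to within $2^{i-n}$. Insert this approximation into a nearly optimal continuous $q$ in formula (4) for $H(\xi_i\mid\mathcal F_i,Y_i)=\gamma$. This shows that the $i$-th summand is at most $\gamma+o(1)$ as $n-i\to\infty$, which proves (ii).

(iii) Let $0<\varepsilon<D$. Suppose that $[Y_0]_K$ lies with probability $t$ in an $\mathcal F_0$-measurable set of $O(2^{(D-\varepsilon)K})$ intervals. Reveal whether it lies in this set, otherwise in the set from (i), or in neither. This gives
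$$H([Y_0]_K\mid\mathcal F_0)\le(D-t\varepsilon)K+o(K).$$
By (ii), $t\to0$ as $K\to\infty$, uniformly over such sets.

Given $\mathcal F_i$, there are $O(1)$ possibilities for $[Y_0]_i$. So on the event $\iota_{i,K}<(D-\varepsilon)K$, the interval $[Y_i]_K$ lies in an $\mathcal F_i$-measurable set of size $O(2^{(D-\varepsilon)K})$. By stationarity, this event has probability $o_{K\to\infty}(1)$, uniformly in $i$. Hence
$$\sup_i\mathbb E(DK-\iota_{i,K})^+=o(K),$$
which also holds trivially if $D=0$.

On the other hand, by telescoping and (ii),
$$\frac1n\sum_{i=1}^n\mathbb E\,\iota_{i,K}\le\frac KnH([Y_0]_{n+K}\mid\mathcal F_0)\longrightarrow DK .$$
So $\limsup_n\frac1n\sum_{i=1}^n\mathbb E(\iota_{i,K}-DK)^+=o(K)$. Markov's inequality finishes the proof. ∎

## 5. The slope has no entropy given the point

For a function $p$ as in (P3), put $\theta_p=\partial_1p/\partial_2p$. Let $\theta=\theta_{p_0}(z_0)$. Up to sign, $\theta$ is the slope at $z_0$ of the curve $\{p_0=Y_0\}$.

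**Proposition 9.** $H([\theta]_n\mid\xi_{[0,2n)})=o(n)$.

*Proof.* Suppose this entropy is at least $\sigma n$ along a sequence of $n$, where $0<\sigma\le1$. Put
$$m=2n,\qquad v=\xi_{[0,m)},\qquad w=\xi_{[m,2m)},\qquad z^v=\Phi_{0,m}(0).$$
Write $\nabla p_0(z^v)=c\,(\vartheta,1)$. Then $c$ and $\vartheta$ are $\mathcal F_m$-measurable, $|c|\asymp|\vartheta|\asymp1$, and $\vartheta=\theta+O(2^{-m})$.

*Step 1: two nearby slopes with the same future.* By Lemma 7, $I(w;\mathcal F_m)=o(n)$. Hence $H([\vartheta]_n\mid v,w)\ge\sigma n-o(n)$.

Fix an integer $R\ge12/\sigma$ and divide the levels from $\lceil\sigma n/4\rceil$ to $n$ into blocks of length $R$. By the chain rule, for large $n$ there is $k\in[\sigma n/4,n]$ such that
$$H([\vartheta]_{k+R}\mid\Theta)\ge\sigma R/2,\qquad\text{where }\Theta=(v,w,[\vartheta]_k).$$
Since $k\asymp n$, the errors $o(n)$ and $o(k)$ are interchangeable.

Take a starred copy of the process, conditionally independent given $\Theta$. Then $|\vartheta-\vartheta^*|\le2^{-k}$. Put
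$$\mathcal H=\mathcal F_m\vee\mathcal F_m^*,\qquad E=\{|\vartheta-\vartheta^*|\ge2^{-k-R}\}\in\mathcal H .$$
Outside $E$, the value of $\vartheta^*$ leaves at most three possibilities for $[\vartheta]_{k+R}$. So
$$\sigma R/2\le H([\vartheta]_{k+R}\mid\Theta,\vartheta^*)\le3+R\,\mathbb P(E),$$
and hence $\mathbb P(E)\ge\sigma/4$.

Apply (5) with $\mathcal A=\mathcal F_m$ and $V=(v,[\vartheta]_k)$. Since $I(\Theta;\mathcal F_m\mid V)\le I(w;\mathcal F_m)$, we get
$$H(X\mid\mathcal E\vee\mathcal F_m^*)=H(X\mid\mathcal E)+o(k)\tag{13}$$
for all finite-valued $X$ and all $\mathcal E\supset\mathcal F_m$ from the first copy.

*Step 2: linearization.* Put $Z=(Z_1,Z_2)=2^m(z_0-z^v)$, which is bounded. Put $Y=Y_m$ and $Y^*=Y_m^*$. The two copies share $(v,w)$, so $z_0^*=z_0+O(2^{-2m})$. By (10) and Taylor's theorem,
$$Y=c(\vartheta Z_1+Z_2)+O(2^{-m}),\qquad Y^*=c^*(\vartheta^*Z_1+Z_2)+O(2^{-m}).\tag{14}$$

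Let $\bar w=\xi_{[m,m+k)}$ and $\bar Z=2^m(\Phi_{0,m+k}(0)-z^v)$. Then $\bar Z=Z+O(2^{-k})$. Define
$$U=2^kY-\lfloor2^kY\rfloor,\qquad W=2^kc(\vartheta^*-\vartheta)\bar Z_1,\qquad\mathcal B=\mathcal H\vee\sigma([Y]_k).$$
Both $U$ and $W$ are bounded, and $W$ is determined by $\mathcal H$ and $\bar w$. Since $m\ge2k$, (14) gives
$$2^k\frac c{c^*}Y^*=\lfloor2^kY\rfloor+U+W+O(2^{-k}).\tag{15}$$

*Step 3: $W$ has negligible entropy.* By (13) and Lemma 8(ii),
$$H([U]_k\mid\mathcal B)=H([Y]_{2k}\mid\mathcal F_m,[Y]_k)+o(k)=Dk+o(k).$$
By (10), $\mathcal F_{m+k}$ leaves $O(1)$ possibilities for $[Y]_k$. Given $\mathcal F_{m+k}$, the variables $[Y]_{2k}$ and $[Y_{m+k}]_k$ determine each other up to $O(1)$ possibilities. So, again by (13),
$$H([U]_k\mid\mathcal B,\bar w)=H([Y_{m+k}]_k\mid\mathcal F_{m+k})+o(k)=Dk+o(k).$$
Subtracting the last two displays gives $I([U]_k;[W]_k\mid\mathcal B)\le I([U]_k;\bar w\mid\mathcal B)=o(k)$.

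By (15), $\mathcal B$ leaves $O(1)$ possibilities for $[Y^*]_k$. Also $\mathcal B$ and $[Y^*]_{2k}$ leave $O(1)$ possibilities for $[U+W]_k$. Hence
$$H([U+W]_k\mid\mathcal B)\le H([Y^*]_{2k}\mid\mathcal F_m^*,[Y^*]_k)+O(1)=Dk+o(k).$$

Both hypotheses of Lemma 5 now hold, with $k$ in place of $n$. Fix $D'\in(D,1)$, which is possible by Lemma 7(iii), and fix a large $K$. In each dyadic interval $J$, select those subintervals $J'$ of relative length $2^{-K}$ for which
$$\mathbb P(Y\in J'\mid\mathcal F_m,\ Y\in J)\ge2^{-D'K}.$$
Transport this selection to $U$ by the $\mathcal B$-measurable map $t\mapsto2^kt-\lfloor2^kY\rfloor$. Then $\mathbb P(B_i)=\mathbb P(\iota_{k+i,K}>D'K)$. Apply Lemma 5, and let $K\to\infty$ using Lemma 8(iii). The result is
$$H([W]_k\mid\mathcal B)=o(k).\tag{16}$$

*Step 4: contradiction.* On $E$ we have $|2^kc(\vartheta^*-\vartheta)|\gtrsim2^{-R}$. So on $E$, the data $\mathcal H$ and $[W]_k$ determine $Z_1$ to within $O_R(2^{-k})$. By (14), adding $[Y]_k$ determines $Z_2$ to the same accuracy. Therefore these data determine $z_m=\Phi_{0,m}^{-1}(z_0)$ to within $O_R(2^{-k})$. By (11), they leave $O_R(1)$ possibilities for $\bar w$.

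Now use (13), Lemmas 7 and 8(i), (6) and (16):
$$\begin{aligned}hk-o(k)=H(\bar w\mid\mathcal H)&\le H(1_E[Y]_k\mid\mathcal H)+H([W]_k\mid\mathcal B)+H(1_{E^c}\bar w\mid\mathcal H)+O_R(1)\\&\le\mathbb P(E)Dk+(1-\mathbb P(E))hk+o(k).\end{aligned}$$
Thus $\gamma\,\mathbb P(E)=o(1)$. This contradicts $\gamma>0$ and $\mathbb P(E)\ge\sigma/4$. ∎

## 6. Proof of Theorem 4

### The affine case (a)

Here $\theta_i=-\alpha_i/\beta_i$ is $\mathcal F_i$-measurable, and $\theta=\theta_0$. Proposition 9 and Lemma 7(i) give $H([\theta]_n)=o(n)$.

For $i<j$ we have $\theta_j/\theta_i=f_u'/g_v'$, where $u=\mathbf a_i\cdots\mathbf a_{j-1}$ and $v=\mathbf b_i\cdots\mathbf b_{j-1}$. These words have length $O(j-i)$. By (P1), both are nonempty once $j-i$ is at least some constant $i_0$.

So for each large $N$ as in (a) there is $M\asymp N$ such that $\theta_0,\theta_{i_0},\dots,\theta_{Mi_0}$ are $\gtrsim N^{-d}$ apart. By stationarity, for a suitable $n=d\log N+O(1)$, every dyadic interval of length $2^{-n}$ contains $\theta$ with probability at most $1/M$. Hence $H([\theta]_n)\ge n/d-O(1)$, a contradiction.

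### The nonlinear cases (b) and (c)

Different pasts give families of curves that are rarely tangent.

**Lemma 10.** *Assume (b) or (c). There are constants $r\in\mathbb N$ and $C>1$ with the following property. Let $p,p^*$ have the form in (P3), with pasts $(\eta,\omega)$ and $(\eta^*,\omega^*)$. Suppose that $\omega$ and $\omega^*$ differ within their last $\ell$ letters. Then for all $Y\in\mathbb R$ and $0<\delta\le1$, the set*
$$\big\{z\in Q:\ p(z)=Y,\ \ \big|\log|\theta_{p^*}(z)/\theta_p(z)|\big|\le\delta\big\}$$
*is covered by at most $C$ balls of radius $C^{\ell+1}\delta^{1/r}$.*

*Proof.* Parametrize the curve $\{p=Y\}$ by $s=\alpha\psi_\eta(x)=\beta\psi_\omega(y)+Y$. The parameter ranges over an interval of length $O(1)$, and the parametrization is uniformly Lipschitz. The function to be estimated is
$$\Delta(s)=\log\frac{\psi_{\eta^*}'}{\psi_\eta'}(x)-\log\frac{\psi_{\omega^*}'}{\psi_\omega'}(y)+\text{const}.$$

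Write $\omega=\tilde\omega v$ and $\omega^*=\tilde\omega^*v$, where $\tilde\omega$ and $\tilde\omega^*$ have different last letters. Put $\kappa_2=\psi_{\tilde\omega^*}\circ\psi_{\tilde\omega}^{-1}$. By (3), along the curve $\psi_{\tilde\omega}(g_vy)=\lambda_2s+s_2$, where $|\lambda_2|\asymp|g_v'|$. The second logarithm in $\Delta$ equals $\log\kappa_2'(\lambda_2s+s_2)$ plus a constant.

In case (c) with $\eta\neq\eta^*$, treat the first logarithm in the same way, obtaining $\kappa_1,\lambda_1,s_1$. Otherwise it is constant; we then set $\lambda_1=0$ and omit the corresponding term. Thus
$$\Delta(s)=\log\kappa_1'(\lambda_1s+s_1)-\log\kappa_2'(\lambda_2s+s_2)+\text{const}.$$
Put $\lambda=\max(|\lambda_1|,|\lambda_2|)$. Since $v$ has length less than $\ell$, we have $2^{-O(\ell)}\le\lambda\le O(1)$. For $j\ge1$,
$$\lambda^{-j}\Delta^{(j)}(s)=\mu_1^j(\log\kappa_1')^{(j)}(t_1)-\mu_2^j(\log\kappa_2')^{(j)}(t_2),\tag{17}$$
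where $\mu_i=\lambda_i/\lambda$, and $t_i=\lambda_is+s_i$ lies in the domain of $\kappa_i$.

The right side of (17) is a continuous function on a compact parameter space. The parameters are the pairs of pasts with different last letters, the points $t_i$, and the numbers $\mu_i$ with $\max|\mu_i|=1$.

We claim that at no parameter does it vanish for all $j\ge1$. If it did, then by analyticity $\kappa_1'(t_1+\mu_1t)/\kappa_2'(t_2+\mu_2t)$ would be constant for small $t$. If some $\mu_i=0$, the other transition would be affine, contrary to strong nonlinearity. If neither is zero, integration would show that $F$ and $G$ share a transition. This proves the claim.

By compactness, there are $r$ and $c>0$ such that at every parameter, (17) has modulus at least $c$ for some $1\le j\le r$. Also (17) is uniformly bounded for $1\le j\le r+1$. So in the variable $t=\lambda s$, the parameter interval splits into $O(1)$ pieces, on each of which one derivative of $\Delta$, of some order $j\le r$, has modulus at least $c/2$.

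On such a piece, $\{|\Delta|\le\delta\}$ has $O(1)$ components by Rolle's theorem. It has length $O(\delta^{1/j})$ by the elementary sublevel set estimate. Returning to the variable $s$ multiplies lengths by $\lambda^{-1}$, which proves the lemma. ∎

We now finish the proof of Theorem 4. Let $\omega=\cdots\mathbf b_{-2}\mathbf b_{-1}$, and let $\omega^{(\ell)}$ be its last $\ell$ letters.

The word $\mathbf b_0\cdots\mathbf b_{N-1}$ determines the second coordinate of $z_0$ to within $O(2^{-N})$. Together with $\mathcal F_0$ and $Y_0$, it determines the first coordinate to the same accuracy. By (11) and Lemma 7(i), this word has entropy at least $\gamma N-O(1)$. By stationarity, so does $\mathbf b_{-N}\cdots\mathbf b_{-1}$, which is a suffix of $\omega$ of length $O(N)$. Specifying that length costs $O(\log N)$ bits. Hence there is $c_1>0$ such that
$$H(\omega^{(\ell)})\ge c_1\ell\quad\text{for all large }\ell.\tag{18}$$

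Put $\Theta=(\xi_{[0,2n)},[\theta]_n)$. By Lemma 7(i) and Proposition 9,
$$I(\Theta;\mathcal F_0)=o(n).$$
Take a starred copy, conditionally independent given $\Theta$. Then $I(\mathcal F_0;\mathcal F_0^*)=o(n)$.

With $C$ and $r$ from Lemma 10, fix $\varepsilon>0$ such that $C^\varepsilon<2^{1/(2r)}$. Put
$$\ell=\lfloor\varepsilon n\rfloor,\qquad k=\lfloor n/(2r)\rfloor,\qquad E=\{\omega^{(\ell)}\ne\omega^{*(\ell)}\}.$$
By (18), $H(\omega^{(\ell)}\mid\omega^{*(\ell)})\ge c_1\ell-o(n)$. By Fano's inequality, $\mathbb P(E)$ is bounded away from zero.

We have $|\theta-\theta^*|\le2^{-n}$ and $z_0^*=z_0+O(2^{-2n})$. Therefore
$$\big|\log|\theta_{p_0^*}(z_0)/\theta_{p_0}(z_0)|\big|=O(2^{-n}).$$
By Lemma 10, on $E$ the data $\mathcal F_0,\mathcal F_0^*,Y_0$ confine $z_0$ to $O(1)$ balls of radius $2^{-k}$. By (11), they leave $O(1)$ possibilities for $\xi_{[0,k)}$. Outside $E$ we use Lemma 7(ii) and (6). This gives
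$$H(\xi_{[0,k)}\mid\mathcal F_0,\mathcal F_0^*,Y_0)\le(1-\mathbb P(E))\gamma k+o(n).$$
By (5) with $V$ constant and Lemma 7(i), the left side equals $\gamma k-o(n)$. This contradiction proves Theorem 4. ∎

## 7. Circle maps

A compact set that is invariant under a smooth expanding map in dimension one has equal Hausdorff and box dimensions. This follows from [Fa, Theorem 3.1], since iterates expand small pieces of the set into the set with bounded distortion. So in Theorems 1 and 2 we have $\dim(A\times B)=\dim A+\dim B$.

To prove that (2) implies (1) in Theorem 1, we may replace $S,T$ by their squares and conjugate by rotations. We then use the same letters for lifts to $\mathbb R$ satisfying
$$S(0)=T(0)=0,\qquad S(x+1)=S(x)+a,\qquad T(y+1)=T(y)+b,$$
with $a,b\ge2$. The maps $f_i(x)=S^{-1}(x+i)$ for $0\le i<a$, and $g_j(y)=T^{-1}(y+j)$ for $0\le j<b$, form analytic systems $F,G$ on $[0,1]$. Closed invariant subsets of the circle lift to invariant sets of these systems. A diffeomorphism between arcs can be cut into finitely many pieces, each of which extends to a map $\varphi$ as in Theorem 4.

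Let $\chi_T=\lim b^{-n}T^n$ be the classical topological conjugacy. It is an increasing homeomorphism of $\mathbb R$ that fixes 0, commutes with integer translations, and satisfies $\chi_T\circ T=b\chi_T$. Define $\chi_S$ likewise. Call $T$ *linearizable* if $\chi_T$ is an analytic diffeomorphism.

### Global charts

Identify a past $\omega$ for $G$ with the $b$-adic integer $\sum_{n\ge1}\omega_{-n}b^{n-1}\in\mathbb Z_b$. The suffix $v$ of length $n$ gives $g_v(y)=T^{-n}(y+j)$, where $j\in[0,b^n)$ is the residue of $\omega$ modulo $b^n$.

The $g_j$ contract a complex strip around $\mathbb R$. So $\psi_\omega$ is analytic on all of $\mathbb R$, has positive derivative, and depends continuously on $\omega$ in $C^1_{\rm loc}$. Moreover,
$$\psi_\omega(\cdot+1)\simeq\psi_{\omega+1},\qquad\psi_\omega\circ T^{-1}\simeq\psi_{b\omega}.\tag{19}$$
Each $\psi_\omega$ maps $\mathbb R$ onto $\mathbb R$. Indeed, if $\omega=\tilde\omega v$, then
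$$\psi_\omega=\frac{\psi_{\tilde\omega}\circ g_v-\psi_{\tilde\omega}(g_v0)}{(\psi_{\tilde\omega}\circ g_v)'(0)}.$$
The range of the numerator contains a fixed neighbourhood of 0, and the denominator tends to 0 as $v$ gets longer. The same statements hold for $F$.

Call a diffeomorphism $\Gamma$ of $\mathbb R$ *admissible* if $\psi_\omega\circ\Gamma\simeq\psi_\eta$ for some pasts $\eta$ of $F$ and $\omega$ of $G$. Admissible maps are analytic, and they have two closure properties.

- By (19), if $\Gamma$ is admissible, then so are $\Gamma\circ S^{-1}$, $T\circ\Gamma$, and $\Gamma(\cdot+i)+j$ for $i,j\in\mathbb Z$.
- If admissible maps converge locally uniformly to a homeomorphism, then the limit is admissible and the convergence holds in $C^1_{\rm loc}$. To see this, pass to subsequences along which the pasts converge. The affine maps $\psi_\omega\Gamma\psi_\eta^{-1}$ then converge to an invertible affine map.

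Write $\tilde\Gamma=\chi_T\Gamma\chi_S^{-1}$. Let $\mathcal L$ be the set of pairs $(\alpha,\beta)$ such that $\tilde\Gamma(x)=\alpha x+\beta$ for some admissible $\Gamma$. Then $\mathcal L$ is closed in $(\mathbb R\setminus\{0\})\times\mathbb R$. It is preserved by each of the maps
$$(\alpha,\beta)\mapsto(\alpha/a,\beta),\quad(b\alpha,b\beta),\quad(\alpha,\beta\pm1),\quad(\alpha,\beta\pm\alpha).\tag{20}$$
Put $\mathcal L_\alpha=\{\beta:(\alpha,\beta)\in\mathcal L\}$.

**Lemma 11.** *If some $\mathcal L_\alpha$ has an accumulation point, then $T$ is linearizable.*

*Proof.* Let $\beta$ and $\beta+\delta_j$ lie in $\mathcal L_\alpha$, with $0\ne\delta_j\to0$. Let $\Gamma$ and $\Gamma_j$ be the corresponding admissible maps. Then
$$R_j:=\Gamma_j\Gamma^{-1}=\chi_T^{-1}(\chi_T+\delta_j)\longrightarrow\mathrm{id}\quad\text{in }C^1_{\rm loc}.$$

The chart $\psi_0$ of $G$ satisfies $\psi_0\circ T=\lambda\psi_0$, where $\lambda=T'(0)>1$. So $\Psi=\psi_0\circ\chi_T^{-1}$ satisfies $\Psi(bx)=\lambda\Psi(x)$. Passing to a subsequence, choose $n_j\ge0$ such that $b^{n_j}\delta_j\to\varepsilon\ne0$. The maps
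$$s\mapsto\Psi(\Psi^{-1}s+b^{n_j}\delta_j)=\lambda^{n_j}(\psi_0R_j\psi_0^{-1})(\lambda^{-n_j}s)$$
have derivatives tending to 1 locally uniformly. Their limit is therefore a translation. This means that $\Psi(x+\varepsilon)=\Psi(x)+c$ for some $c\ne0$.

Since $\Psi(0)=0$, we get $\Psi(i\varepsilon)=ic$ for all $i\in\mathbb Z$. Hence $\lambda=b$ and $\Psi(i\varepsilon b^{-n})=icb^{-n}$. By continuity $\Psi$ is linear, so $\chi_T$ is a multiple of $\psi_0$. ∎

The next lemma is a special case of a theorem of Gao and Shen [GS, Theorem 1.1], who use the group structure of $\mathbb Z_b$. Lemma 11 gives a short proof.

**Lemma 12.** *If $T$ is not linearizable, then $G$ is strongly nonlinear.*

*Proof.* Suppose some transition is affine. By the normalization of charts, $\psi_{\omega+\delta}=\psi_\omega$ for some $\omega$ and some $\delta\ne0$. By (19) and the density of $\mathbb Z$ in $\mathbb Z_b$, this then holds for every $\omega$. So $\psi_{i\delta}=\psi_0$ for all $i\in\mathbb Z$.

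Write $i\delta=j+b^n\zeta$ with $0\le j<b^n$. By (3),
$$\psi_\zeta(T^{-n}(\cdot+j))\simeq\psi_0\circ T^{-n}.$$
Thus $x\mapsto T^{-n}(T^nx+j)$ is admissible for the pair $(T,T)$, and $jb^{-n}\in\mathcal L_1$ for that pair. The group $\mathbb Z_b$ is torsion-free, so the order of $\delta$ modulo $b^n$ is unbounded. Hence $\mathcal L_1\cap[0,1]$ is infinite, and $T$ is linearizable by Lemma 11. ∎

**Lemma 13.** *If $F$ and $G$ are strongly nonlinear and share a transition, then $\mathcal L\ne\emptyset$.*

*Proof.* The relation $\kappa_2\circ L\simeq\kappa_1$ extends to $\mathbb R$ by analyticity. So there are a diffeomorphism $\Gamma$ of $\mathbb R$ and pasts $\eta\ne\eta^*$, $\omega\ne\omega^*$ with
$$\psi_\omega\circ\Gamma\simeq\psi_\eta,\qquad\psi_{\omega^*}\circ\Gamma\simeq\psi_{\eta^*}.$$

*Step 1: $|\Gamma'|\asymp1$ on $\mathbb R$.* Given $x$, put $i=\lfloor x\rfloor$ and $j=\lfloor\Gamma(x)\rfloor$. The map $\Gamma(\cdot+i)-j$ satisfies the same relations for the pasts $\eta+i$, $\eta^*+i$, $\omega+j$, $\omega^*+j$. So the corresponding transitions satisfy $\kappa_{2,x}\circ L_x\simeq\kappa_{1,x}$. Here $L_x$ is affine, its slope has modulus $\asymp|\Gamma'(x)|$, and its graph meets a fixed bounded set.

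The differences $\eta^*-\eta$ and $\omega^*-\omega$ are unchanged by these shifts. Hence subsequential limits of $\kappa_{1,x}$ and $\kappa_{2,x}$ are again transitions. Suppose $\Gamma'(x)\to0$ along a sequence. Then the identity
$$\log\kappa_{1,x}'=\log\kappa_{2,x}'\circ L_x+\text{const}$$
shows that a limit of $\kappa_{1,x}$ is affine, which is impossible. The symmetric argument excludes $|\Gamma'(x)|\to\infty$.

*Step 2: zooming out.* The maps $\chi_S$ and $\chi_T$ differ from the identity by at most 1. So for some $C$ and all $x,y$,
$$C^{-1}|x-y|-C\le|\tilde\Gamma(x)-\tilde\Gamma(y)|\le C|x-y|+C.$$
For each $n$ choose $m$ with $b^m\asymp a^n$. Let $u,v$ be the suffixes of $\eta,\omega$ of lengths $n,m$. By (3), $\Gamma_n=g_v\Gamma f_u^{-1}$ is admissible. We have
$$\tilde\Gamma_n(x)=b^{-m}\big(\tilde\Gamma(a^nx-i)+j\big)$$
for some $0\le i<a^n$ and $0\le j<b^m$. These maps are bounded at 0. They satisfy uniform bi-Lipschitz inequalities up to additive errors tending to zero. So a subsequence converges locally uniformly to a bi-Lipschitz homeomorphism $\tilde\Gamma_\infty$, and $\Gamma_\infty$ is admissible.

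*Step 3: zooming in.* Let $x_0$ be a point where $\tilde\Gamma_\infty$ is differentiable; the derivative there is nonzero. With $b^m\asymp a^n$, the maps
$$x\mapsto b^m\tilde\Gamma_\infty\big(a^{-n}(x+\lfloor a^nx_0\rfloor)\big)-\lfloor b^m\tilde\Gamma_\infty(x_0)\rfloor$$
correspond to admissible maps, by the first closure property. A subsequence converges locally uniformly to an invertible affine map, which gives a point of $\mathcal L$. ∎

**Lemma 14.** *If $\mathcal L\ne\emptyset$ and $T$ is not linearizable, then $S$ and $T$ are commensurable.*

*Proof.* By Lemma 11, no $\mathcal L_\alpha$ has an accumulation point. Each is invariant under translation by $\mathbb Z+\alpha\mathbb Z$. So every $\alpha$ with $\mathcal L_\alpha\ne\emptyset$ is rational.

The set of these $\alpha$ is closed in $\mathbb R\setminus\{0\}$, since $\beta$ can be reduced modulo 1. By (20), it is invariant under multiplication by $b^m/a^n$ for $m,n\ge0$. If $a$ and $b$ were multiplicatively independent, it would contain a half-line. Hence $a^n=b^m=:q$ for some $n,m\ge1$.

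Fix $\alpha=r_2/r_1$ with $\mathcal L_\alpha\ne\emptyset$. The finite set $\mathcal L_\alpha/\mathbb Z$ is invariant under multiplication by $q$, so it contains a periodic point $\beta$. After replacing $(n,m)$ by a multiple, $(q-1)\beta\in\mathbb Z$. The admissible map $\Gamma$ with $\tilde\Gamma(x)=\alpha x+\beta$ then satisfies
$$\Gamma(x+r_1)=\Gamma(x)+r_2,\qquad\Gamma\circ S^n=T^m\circ\Gamma-(q-1)\beta .$$
This is commensurability. ∎

### Proof of Theorem 1

Suppose $S$ and $T$ are not commensurable. Both statements of the theorem are unchanged by analytic conjugacy, so we may assume that a linearizable map is linear. There are three cases.

*Both maps are linear.* Then $t=\log a/\log b$ is irrational. If $q$ is the denominator of a convergent of $t$, then $|it-j|\ge1/(2q)$ for all $0<i<q$ and $j\in\mathbb Z$. So Theorem 4(a) applies, with $d=2$ and $N=q-1$ for large $q$.

*Exactly one map is linear.* By symmetry we may assume it is $S$. Lemma 12 and Theorem 4(b) apply.

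*Neither map is linearizable.* By Lemma 12, both systems are strongly nonlinear. By Lemmas 13 and 14, they share no transition. So Theorem 4(c) applies.

Conversely, suppose $S$ and $T$ are commensurable. Then $\Gamma$ conjugates a lift of $S^n$ to $\mathbb R/r_1\mathbb Z$ with a lift of $T^m$ to $\mathbb R/r_2\mathbb Z$. Two inverse branches of a high iterate of the first lift generate a Cantor set $E$ of dimension $s\in(0,1)$.

Project $E$ and $\Gamma E$ to $\mathbb R/\mathbb Z$, and add finitely many forward images to obtain closed invariant sets $A$ and $B$. Both have dimension $s$. For a suitable local branch $\varphi$ of $\Gamma$,
$$\dim(A\cap\varphi^{-1}B)=s>\max\{0,2s-1\}.$$
So (1) fails. ∎

## 8. Continued fractions and orbits

*Proof of Theorem 2.* The maps $g_j(y)=1/(j+y)$, $1\le j\le M$, form an analytic system on $[1/(M+1),1]$, and $B$ is an invariant set of it. In terms of the convergents $P_n/Q_n=[0;c_1,\dots,c_n]$,
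$$g_{c_1\cdots c_n}(y)=\frac{P_n+P_{n-1}y}{Q_n+Q_{n-1}y},\qquad\frac{Q_{n-1}}{Q_n}=[0;c_n,\dots,c_1].$$
Hence, in the coordinate $y$,
$$\psi_\omega(y)\simeq\frac y{1+\rho_\omega y},\qquad\rho_\omega=[0;\omega_{-1},\omega_{-2},\dots].$$
Distinct pasts give distinct poles. So every transition is a non-affine Möbius map, and the system is strongly nonlinear.

If $A$ is self-similar, Theorem 4(b) applies. If $A$ is invariant under a linearizable circle map, it applies after conjugation. Otherwise the system of the circle map is strongly nonlinear by Lemma 12. Its transitions are analytic on all of $\mathbb R$, whereas a non-affine real Möbius map has a real pole. So the two systems share no transition, and Theorem 4(c) applies. ∎

*Proof of Corollary 3.* We follow Furstenberg's reduction [Fu]. Replacing a map by its square does not change the dimensions of orbit closures, so we may use the systems constructed above.

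Let $A$ be a closed invariant set of dimension $s$, and let $\varepsilon>0$. Consider the minimal words $u$ with $|f_u(I_F)|\le r$ for which $f_u(I_F)$ meets $A$. Since $A$ has box dimension $s$, there are at most $r^{-s-\varepsilon}$ of them when $r$ is small. The attractor of these maps $f_u$ contains $A$ and, for small $r$, has dimension at most $s+2\varepsilon$. Adding finitely many forward images makes it invariant. Only countably many sets arise in this way, even if the bound $M$ on partial quotients is allowed to vary.

If the two orbit closures of $x$ have dimensions summing to less than 1, then $x$ lies in the intersection of two sets from these countable families whose dimensions also sum to less than 1. By Theorem 1 or 2, each such intersection has packing dimension zero. ∎

Theorem 4 does not settle affine pairs that fail the Diophantine condition (a), or pairs of strongly nonlinear Möbius systems that share a transition.
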